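\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{{\mathbb{S}^{N-1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Co}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{exa}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Convergence of the Peierls--Nabarro equation\\
to an integral anisotropic Brakke flow}
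\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\footnotesize
\noindent\textsc{Abstract.} We study diffusion-reaction equations with an
anisotropic singular integral term of order one and a periodic potential. In
every dimension, and for arbitrary uniformly bounded periodic initial data with
energy of order $|\ln\eps|$, we prove that the energy measures converge, along a
subsequence and for all times, to a Brakke flow for the anisotropic line
tension. The multiplicities are integers, the mobility is given by a Green--Kubo
formula, and the limit of the solutions is transported by the flow. This is the
theorem of Ilmanen and Tonegawa for the phasefield model of dislocations. The
proof uses no monotonicity formula, Modica inequality or corrector.
\end{quote}

\section{Introduction}

This paper derives the line tension dynamics of dislocations from their
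phasefield model, as a gradient flow and past all singularities. The initial
dislocations may have either orientation. They may touch, pile up or annihilate,
and their cores need not be formed.

\paragraph{The Peierls--Nabarro equation.} For $t>0$ and
$x\in\T=\R^N/\Z^N$, $N\ge2$, we consider
\begin{equation}\label{eq:pn}
\partial_tu^\eps+\frac1{\eps^2|\ln\eps|}\big\{\eps Au^\eps+W'(u^\eps)\big\}=0,
\end{equation}
where $W$ is periodic with wells at the integers and
$$
Au(x)=\mathrm{p.v.}\!\int_{\R^N}\big(u(x)-u(x+z)\big)J(z)\,dz,\qquad
J(z)=g\Big(\frac z{|z|}\Big)\frac1{|z|^{N+1}} .
$$
\begin{exa}
The classical model has $W(u)=1-\cos2\pi u$. The bistable cubic non-linearity is
obtained by extending $u^2(1-u)^2$ periodically from $[0,1]$. If $g$ is
constant, $A$ is a multiple of $(-\Delta)^{1/2}$.
\end{exa}

\paragraph{Phasefield theory and Brakke flows.} There are two global theories
for the Allen--Cahn equation. Evans, Soner and Souganidis \cite{ess} showed that
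the front stays in the level-set flow. Ilmanen \cite{il} showed that the energy
converges to a flow in the sense of Brakke \cite{br}, and Tonegawa \cite{to}
showed that its multiplicities are integers; see \cite{ht} for stationary
solutions. The second theory follows the energy, and it still gives an equation
of motion when the level set fattens. It was extended to Ginzburg--Landau
vortices in \cite{bos}, although integrality fails for them \cite{ps}.

For \eqref{eq:pn}, the first theory was begun by Imbert and Souganidis
\cite{is}, under assumptions on traveling waves and correctors. For constant
$g$, Patrizi and Vaughan \cite{pv1,pv2} removed these assumptions and treated
well-prepared, smooth, nested loops of one orientation. They point out that the
jumps of the limit cannot be located in case of fattening, and they leave
collisions aside. See also \cite{dfm} for a sharp front model, \cite{gom} for
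$N=1$, and \cite{hp} for operators of order less than one. To our knowledge, the
second theory has not been available for \eqref{eq:pn}, even for $N=2$, constant
$g$ and two wells. Kumar \cite{ku} studied rectifiability for the stationary
isotropic problem, leaving integrality open.

\paragraph{Motivations.} For $N=2$, $u^\eps$ is the slip along a plane of a
crystal \cite{kco}. Every smooth, even, uniformly convex line tension comes from
some $g>0$. This includes isotropic elasticity with any Poisson ratio in
$(-1,1/2)$. The energy, divided by $|\ln\eps|$, is known to $\Gamma$-converge to
the line tension \cite{gm,cgm}. The question is whether the gradient flows
converge too. An obstacle is that two dislocations at distance $\eps^{a}$,
$0<a<1$, interact with an energy comparable to their own. A bundle of
dislocations could therefore carry a non-integer tension and move at a wrong
speed. We show that such bundles are negligible at almost every time.

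\paragraph{Description of the results.} The main result is
Theorem~\ref{thm:main}. Ilmanen's proof rests on a Modica-type inequality and on
Huisken's monotonicity formula, and neither is available for \eqref{eq:pn}. For
anisotropic surface energies even the stationary monotonicity identity is lost
\cite{al74}. Moreover, the energy only bounds the area of the cores by
$|\ln\eps|$, and it is this area that determines the drag.

Our proof has three ingredients. First, we touch $u^\eps$ with a barrier around
every point. At most contact points the non-local term forces $u^\eps$ to be a
single flat layer, and a covering argument shows that contact points are
abundant at every scale. Second, the potential energy acts as a pressure in the
stress tensor. A compensated compactness lemma shows that this pressure cannot
concentrate on the small set that the contact points miss. Third, near contact
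points a Pohozaev-type identity gives a sharp upper bound on the potential
energy, and a single layer already exhausts it.

\paragraph{Additional comments.} Several ideas come from earlier work. Barriers
made of several layers appear in \cite{gom,pv2}. The integral estimate at a
contact point and the choice of a good scale follow Savin \cite{sa} and
Caffarelli and Silvestre \cite{cs}. Lemma~\ref{lem:spread} is in the spirit of
\cite{dpr,se} and of the quantitative results \cite{bw,ft,dgpr}. Here the
ellipticity degenerates and the positivity is only approximate, so we give a
separate proof. Averaging entropy over scales is familiar in fractal geometry
\cite{hs}. Integrality is derived from Allard's constancy lemma as in
\cite{al86,dr}, and the transport equation is derived as in \cite{mr,st}. For
anisotropic Brakke flows obtained by elliptic regularization, see \cite{adms}.
We use the maximum principle, so vector-valued slips are not covered.

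\paragraph{Organization of the article.} Section~\ref{sec:prel} contains the
assumptions and preliminary facts. In Section~\ref{sec:result} we state the
theorem and reduce it to Proposition~\ref{prop:structure}, on the fine structure
of $u^\eps$. Barriers are constructed in Section~\ref{sec:barrier}.
Section~\ref{sec:structure} proves Proposition~\ref{prop:structure}, except for
the compensated compactness lemma, which is proved in Section~\ref{sec:spread}.

\paragraph{Notation.} We set $L=|\ln\eps|$ and $\delta_zf=f(\cdot+z)-f$.
Functions on $\T$ are viewed as periodic functions. We fix $T>0$ and put
$I=(\eps^2L,T)$. The norm of $L^1(I\times\T)$ is $\|\cdot\|$. The time slices of
$E\subset I\times\T$ are $E_t$, and $\Nb_r(E)$ is the spatial $r$-neighbourhood,
taken slice by slice. We write $(a\otimes b)_{ij}=a_ib_j$,
$(\dv Y)_i=\sum_j\partial_jY_{ij}$ and $Y:DX=\sum Y_{ij}\partial_jX_i$. A
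smooth, radial, compactly supported mollifier at scale $s$ is denoted by
$\varrho_s$, and the Gaussian of variance $s^2$ by $G_s$. Constants $c,C>0$
depend only on $T$ and on the data of Assumption~\ref{as}. The symbol $o(1)$
refers to $\eps\to0$, and $\eps$ is always small.

\section{Preliminaries}\label{sec:prel}

\subsection{Assumptions and standing wave}

The potential energy density, the energy density and the energy measure are
$$
p=\frac{W(u^\eps)}\eps,\qquad e=\frac14\int|\delta_zu^\eps|^2J\,dz+p,\qquad
\mu^\eps_t=\frac{2\pi}L\,e(t,x)\,dx .
$$
\begin{assumption}\label{as}
The function $g\in C^\infty(\Sp)$ is even and positive. The potential
$W\in C^{2,1}(\R)$ is $1$-periodic, vanishes on $\Z$, is positive elsewhere, and
$W''(0)>0$. There is an integer $M$ such that $|u^\eps(0,\cdot)|\le M$ and
$\mu_0^\eps(\T)\le M$.
\end{assumption}

The symbol of $A$ is
$$
\ph(\xi)=\int(1-\cos\xi\cdot z)J\,dz=\frac\pi2\int_\Sp|\xi\cdot\omega|\,g(\omega)\,d\omega .
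$$
For $|\nu|=1$ we have
$D^2\ph(\nu)=\pi\int_{\Sp\cap\nu^\perp}\omega\otimes\omega\,g$, so $\ph$ is a
smooth, uniformly convex norm. Let $\ph^\circ$ be the dual norm,
$\Sigma=\{\ph=1\}$, and $n^*=D\ph(n)$ for $n\in\Sigma$. Then $n\cdot n^*=1$ and
\begin{equation}\label{eq:convex}
|\xi\cdot n^*|\le1-c\dist(\xi,\pm n)^2\qquad(\xi,n\in\Sigma).
\end{equation}

By Cabr\'e and Sol\`a-Morales \cite{csm}, there is an increasing solution of
$(-\Delta)^{1/2}q+W'(q)=0$ on $\R$ with $q(-\infty)=0$, $q(0)=\frac12$,
$q(+\infty)=1$, and
\begin{equation}\label{eq:decay}
\frac c{1+r^2}\le\dot q(r)\le\frac C{1+r^2}.
\end{equation}
A \emph{layer} is a function $U=k+q(\xi\cdot(x-x_0)/\eps)$ with $k\in\Z$ and
$\xi\in\Sigma$. It is a stationary solution of \eqref{eq:pn} on $\R^N$. Its
\emph{midplane} is $x_0+\xi^\perp$.

Let $\gamma$ be the continuous $1$-periodic function with $\gamma(q)=\dot q$, and
set
$$
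\kappa=\int\dot q^2=\int_0^1\gamma,\qquad h(u)=\frac1\kappa\int_0^u\gamma,\qquad
w=h(u^\eps).
$$
We have $\gamma\le CW$ by \eqref{eq:decay}, and $|u-h(u)|^2\le CW(u)$.

\subsection{Energy and stress}

We write $u$ for $u^\eps$ and put $\nu=Du/|Du|$, with any unit value where
$Du=0$. The maximum principle gives $|u|\le M$. In the variables
$(t/(\eps^2L),x/\eps)$ the equation does not depend on $\eps$, so Duhamel's
formula and the usual bootstrap show that $u$ is a classical solution with
\begin{equation}\label{eq:reg}
\eps|Du|+\eps^2|D^2u|+\eps^2L|\partial_tu|\le C,\qquad |Dw|\le Cp
\qquad\text{on }I\times\T .
\end{equation}
The energy identity gives
\begin{equation}\label{eq:energy}
\mu^\eps_t(\T)+2\pi\eps\int_0^t\!\!\int_\T(\partial_tu)^2\le M .
\end{equation}

\begin{lem}\label{lem:grad}
There is a fixed $0\le\mathcal G\in L^1(\R^N)$ such that, with
$\mathcal G_\eps=\eps^{-N}\mathcal G(\cdot/\eps)$, we have
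$\eps|Du|^2\le\mathcal G_\eps*p+o(1)$, the error being small in $L^1(I\times\T)$.
\end{lem}
\begin{proof}
Differentiating \eqref{eq:pn} gives
$$
(\eps A+W''(0))Du=(W''(0)-W''(u))Du-\eps^2L\,D\partial_tu .
$$
The resolvent $(\eps A+W''(0))^{-1}$ is the convolution with a positive
integrable kernel at scale $\eps$. The first term on the right is at most
$CW(u)^{1/2}/\eps$, and we apply Jensen's inequality to it. Since
$\eps D(\eps A+W''(0))^{-1}$ is bounded on $L^2$, the second term contributes
$O(\eps^2L^2)$ by \eqref{eq:energy}.
\end{proof}

The \emph{stress} is $S=S^0[u]+p\,\Id$, where
$$
S^0[f](x)=\frac{\Id}2\int|\delta_zf(x)|^2J\,dz
+\frac14\int\!\!\int_0^1|\delta_zf(x-\tau z)|^2\,DJ(z)\otimes z\,d\tau\,dz .
$$
By a change of variables, $\int S:DX$ is the derivative of the energy when $u$ is
transported by the vector field $X$. Hence
\begin{equation}\label{eq:div}
\dv S=F:=-\eps L\,\partial_tu\,Du,\qquad\|S\|\le CL,\qquad\|F\|\le CL^{3/2},
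\end{equation}
the last bound following from \eqref{eq:energy} and Lemma~\ref{lem:grad}. With
$\mathcal J=2J\,\Id+DJ\otimes z$, an integration by parts gives
\begin{equation}\label{eq:P}
\int(1-\cos\xi\cdot z)\mathcal J\,dz=\frac\pi2\int_\Sp|\xi\cdot\omega|\,\mathcal J\,d\omega
=P(\xi):=\ph(\xi)\Id-\xi\otimes D\ph(\xi).
\end{equation}

Let $\Co$ be the closed convex cone generated by $\Id$ and the matrices $P(\xi)$.
On $\Co$ we have $|Y|\le C\tr Y$. The \emph{excess} of a matrix is defined by
$$
\ex_n(Y)=n^*\cdot Yn\quad(n\in\Sigma),\qquad\ex(Y)=\min_{n\in\Sigma}\ex_n(Y).
$$
By \eqref{eq:convex},
\begin{equation}\label{eq:ex}
\ex_n(P(\xi))=1-(\xi\cdot n^*)(n\cdot\xi^*)\ge c\dist(\xi,\pm n)^2\qquad(\xi\in\Sigma).
\end{equation}
The next lemma says that averages of $S$ lie in $\Co$ up to a lower order term.

\begin{lem}[Localization]\label{lem:loc}
For $\zeta\in C_c^\infty(\R^N)$ and bounded Lipschitz $f$,
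$$
\int\zeta^2S^0[f]=\frac12\int P(\xi)\,|\widehat{\zeta f}|^2d\xi+\mathcal R(f),\qquad
\mathcal R(f)=\iint|f(x)-f(y)|^2k_1+\int f^2k_2 .
$$
Here $k_1,k_2$ are integrable and independent of $f$, $\spt k_2\subset\spt\zeta$,
and $\iint_{|x|+|y|>R}|k_1|\le C_\zeta/R$.
\end{lem}
\begin{proof}
With $z=x-y$, the left-hand side is
$$
\frac14\iint|f(x)-f(y)|^2\Big[(\zeta^2(x)+\zeta^2(y))J(z)\Id+\overline{\zeta^2}\,DJ(z)\otimes z\Big],
$$
where $\overline{\zeta^2}$ is the mean of $\zeta^2$ on the segment $[x,y]$.
Replace the bracket by $\zeta(x)\zeta(y)\mathcal J(z)$. The difference vanishes
unless $[x,y]$ meets $\spt\zeta$, and for fixed $z$ its $L^1$ norm in $x$ is at
most $C_\zeta\min(|z|^2,1)|z|^{-N-1}$. This gives $k_1$. Next,
\begin{multline*}
\zeta(x)\zeta(y)|f(x)-f(y)|^2=|(\zeta f)(x)-(\zeta f)(y)|^2\\
-(\zeta(x)-\zeta(y))\big((\zeta f^2)(x)-(\zeta f^2)(y)\big).
\end{multline*}
The first term is computed by Plancherel's formula and \eqref{eq:P}. Since
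$\mathcal J$ is even, the second gives
$k_2=\frac12\zeta\;\mathrm{p.v.}\!\int\delta_z\zeta\,\mathcal J\,dz$.
\end{proof}

\subsection{Geometric motion}

The limit motion has velocity $v=m(\nu)H$, where $H$ is the anisotropic mean
curvature vector and the mobility is
\begin{equation}\label{eq:mob}
m(\nu)=\frac{\ph(\nu)}{2\pi\kappa}.
\end{equation}
In terms of the signed distance $\mathsf d$, the speed is
$\frac12\frac{\ph(\nu)}\kappa\int_{\Sp\cap\nu^\perp}D^2\mathsf d\,\omega\cdot\omega\,g$.
This is the Green--Kubo formula of \cite{is}, with the factor $\frac12$ as in
\cite{pv2}.

\begin{defi}[Integral Brakke flow]\label{def:brakke}
A family $(\mu_t)_{t\ge0}$ of finite measures on $\T$ is an \emph{integral Brakke
flow} for $(\ph,m)$ if the following holds.
\begin{itemize}
\item[(i)] For a.e.\ $t$, $\mu_t=\ph(\nu)\,\theta\,\Hs^{N-1}\llcorner\Gamma_t$,
where $\Gamma_t$ is rectifiable with unit normal $\nu$ and $\theta$ is a positive
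integer-valued function.
\item[(ii)] There is $H\in L^2(d\mu_t\,dt)$, parallel to $\nu$, such that for
a.e.\ $t$ and all smooth $X$,
$$
\int_{\Gamma_t}P(\nu):DX\;\theta\,d\Hs^{N-1}=-\int_{\Gamma_t}H\cdot X\;\theta\,d\Hs^{N-1}.
$$
\item[(iii)] With $v=m(\nu)H$, for all $0\le t_1<t_2$ and all smooth $\zeta\ge0$,
$$
\int\zeta\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_{\Gamma_t}
\Big(\ph(\nu)\partial_t\zeta+(v\cdot\nu)D\ph(\nu)\cdot D\zeta-\zeta\,v\cdot H\Big)\theta\,d\Hs^{N-1}dt .
$$
\end{itemize}
\end{defi}
Smooth solutions of $v=m(\nu)H$ satisfy (iii) with equality.

We use two known facts from geometric measure theory.

\smallskip\noindent\textbf{(R)} \emph{Rectifiability}
\cite[Theorem~1.3 and Section~3]{adhr}. Suppose that a matrix-valued measure has
a measure as its divergence, has a polar of rank at least $N-1$ almost
everywhere, and is carried by a set of finite $\Hs^{N-1}$ measure. Then it equals
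$Y\Hs^{N-1}\llcorner\Gamma$, with $\Gamma$ rectifiable and $Y\nu_\Gamma=0$.

\smallskip\noindent\textbf{(C)} \emph{Strong constancy} \cite{al86},
\cite[Lemma~2.1]{adhr}. Suppose that functions $f_j\ge0$ on a ball converge weakly
as measures to a constant, and that $Df_j=\dv Y_j+X_j$ with $Y_j,X_j\to0$ in
$L^1$. Then $f_j$ converges in $L^1_{\rm loc}$.

\section{The convergence result}\label{sec:result}

\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
Let $u^\eps$ solve \eqref{eq:pn} under Assumption~\ref{as}. Every sequence
$\eps\to0$ has a subsequence along which the following holds.
\begin{itemize}
\item[(i)] $\mu_t^\eps\rightharpoonup\mu_t$ for every $t\ge0$, and $(\mu_t)$ is
an integral Brakke flow for $(\ph,m)$, with $m$ given by \eqref{eq:mob}.
\item[(ii)] For every $T$, $u^\eps\to\bar u$ in $C([0,T];L^1(\T))$, where
$\bar u\in BV((0,T)\times\T;\Z)$. For a.e.\ $t$, the measure $D\bar u(t)$ is
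carried by $\Gamma_t$, and $\theta-|\bar u^+-\bar u^-|$ is an even non-negative
integer $\Hs^{N-1}$-a.e.\ on $\Gamma_t$. Moreover,
$$
\partial_t\bar u+v\cdot D\bar u=0 .
$$
\end{itemize}
\end{thm}

\begin{rem}
Every bounded function in $BV(\T;\Z)$ is the limit of admissible data, obtained
by mollifying it at scale $\eps$. By (ii), the flow cannot vanish while $\bar u$
is not constant. If the $u^\eps$ are stationary, the proof gives $H=0$, so the
limit is an integral varifold which is stationary for $\ph$.
\end{rem}

The theorem follows from a description of $u^\eps$ near most points of its
cores. For $\eta>0$, let $\La^\eta$ be the set of $(t,x)\in I\times\T$ such that
$u(t,x)=k+\frac12$ for some $k\in\Z$ and, for some $\xi\in\Sigma$, the function
$y\mapsto u(t,x+\eps y)-k-q(\xi\cdot y)$ has norm at most $\eta$ in
$C^1(B_{1/\eta})$. Set
$$
r_*=e^{-\sqrt L},\qquad s_*=r_*^2 .
$$

\begin{prop}[Structure of the solutions]\label{prop:structure}
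Under Assumption~\ref{as}:
\begin{itemize}
\item[(a)] $\|p\|+\eps\||Du|^2\|\le C$.
\item[(b)] There is $\eta=\eta_\eps\to0$ such that, whenever
$\Omega=\Omega_\eps\to\infty$, the integral of $p$ outside
$\Nb_{\Omega\eps}(\La^\eta)$ tends to $0$.
\item[(c)] $\eps^{-1}\|(\eps\ph(Du)-\gamma(u))^2\|\to0$.
\item[(d)] Uniformly in $s\in[\eps L,s_*]$,
$$
\int_I\!\int_\T p(x)\;s^{-N}\!\!\int_{B_s}\big|w(x+z)-\lfloor u(x)\rfloor-\un_{\{z\cdot\nu(x)>0\}}\big|\,dz\,dx\,dt\to0 .
$$
\item[(e)] If $\mu^\eps_t\rightharpoonup\mu_t$ for all $t$, then
$\Hs^{N-1}(\spt\mu_t)<\infty$ for a.e.\ $t$.
\end{itemize}
\end{prop}
Its proof is postponed to Section~\ref{sec:structure}.

\subsection{Proof of Theorem~\ref{thm:main}}

By a diagonal argument it is enough to work on $[0,T]$. The letters (a)--(e)
refer to Proposition~\ref{prop:structure}. By (a),
\begin{equation}\label{eq:uw}
\|(u-w)^2\|\le C\eps,\qquad\||D(u-w)|^2\|\le C/\eps,\qquad\|Dw\|+\|F\|/L\le C .
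\end{equation}

\noindent\textbf{Step 1: the energy and the stress become local.} We claim that
\begin{equation}\label{eq:local}
\int_I\sup_\zeta\Big|\int\zeta\Big(\frac{2\pi}LS-P(Dw)\Big)\Big|dt
+\int_I\sup_\zeta\Big|\int\zeta\Big(\frac{2\pi}Le-\ph(Dw)\Big)\Big|dt\to0,
\end{equation}
where the suprema are over $|\zeta|\le1$, $|D\zeta|\le L/s_*$. We treat $S$. The
proof for $e$ is the same with $J$ in place of $\mathcal J$.

By \eqref{eq:uw}, $u-w$ is bounded in $L^2(I;H^{1/2})$. Hence
$\|S-S^0[w]\|\le C\sqrt L$. We also have
$\||\delta_zw|^2\|\le C\min(|z|^2/\eps,|z|,1)$. Up to $o(L)$ we may therefore
replace $\int\zeta S$ by
$$
\frac14\int_{\eps L<|z|<s_*/L^2}\Big(\int\zeta|\delta_zw|^2dx\Big)\mathcal J(z)\,dz ;
$$
note that $\zeta$ varies by at most $1/L$ over the distance $|z|$. The inner
integral is
$$
\int_0^1\!\!\int\zeta(x-\tau z)\;z\cdot Dw(x)\,\big[w(x+(1-\tau)z)-w(x-\tau z)\big]dx\,d\tau .
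$$
By (d) and $|Dw|\le Cp$, the bracket can be replaced by the sign of
$z\cdot\nu(x)$. The error is $o(1)$ on each dyadic annulus in $z$, uniformly.
What remains is
$\frac L4\int\zeta\int_\Sp|\omega\cdot Dw|\mathcal J\,d\omega\,dx+o(L)$, and
\eqref{eq:P} gives \eqref{eq:local}.

\medskip\noindent\textbf{Step 2: the local energy identity.} For a fixed smooth
$\zeta(t,x)$, equation \eqref{eq:pn} gives
$$
\frac d{dt}\int\zeta e=\int e\,\partial_t\zeta-\eps L\int\zeta(\partial_tu)^2-\int\partial_tu\,\mathcal Ku,
\qquad\mathcal Kf=\frac12\int\delta_z\zeta\,\delta_zf\,J\,dz .
$$
The operator $\mathcal K$ is bounded on $L^2(\T)$, because $zJ(z)$ is an odd
Calder\'on--Zygmund kernel. By \eqref{eq:energy}, the times $t<\eps^2L$
contribute $o(1)$ to the integral of the last term. On $I$ we may replace
$\partial_tu\,\mathcal Ku$ by $\partial_tu\,\mathcal Kw$, and then by
$\partial_tw\,\mathcal Kw$. Both errors are $O(1)$ by \eqref{eq:energy} and
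\eqref{eq:uw}; for the second one, integrate by parts in time.

We have $|\mathcal Kw|\le CL$. Applying (d) on each dyadic annulus between
$\eps L$ and $s_*$, and using that $zJ$ is odd, we get
$$
\Big\|p\,\Big|\frac{2\pi}L\mathcal Kw-D\zeta\cdot D\ph(\nu)\Big|^2\Big\|\to0 .
$$
Since $|\partial_tw|\le C(\eps p)^{1/2}|\partial_tu|$, it follows that, uniformly
in $0\le t_1<t_2\le T$,
\begin{multline}\label{eq:localenergy}
\int\zeta\,d\mu^\eps_t\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\partial_t\zeta\,d\mu_t^\eps\,dt
-2\pi\eps\int_{t_1}^{t_2}\!\!\int\zeta(\partial_tu)^2\\
-\int_{(t_1,t_2)\cap I}\int\partial_tw\,D\zeta\cdot D\ph(\nu)+o(1).
\end{multline}

Define $a=\gamma(u)^2/(\eps\kappa\ph(\nu))$. Where $\gamma(u)>0$, define
$v^\eps=-\eps\ph(\nu)\,\partial_tu\,\nu/\gamma(u)$, and let $v^\eps=0$ elsewhere.
Direct computation and (c) give
\begin{equation}\label{eq:v}
\begin{gathered}
\partial_tw=-(v^\eps\cdot\nu)\,a,\qquad2\pi\eps(\partial_tu)^2\ge\frac{|v^\eps|^2}{m(\nu)}\,a,\\
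\big\|a-|Dw|\big\|\to0,\qquad\Big\|\frac{2\pi}LF-\frac{v^\eps}{m(\nu)}\,a\Big\|\to0 .
\end{gathered}
\end{equation}

\noindent\textbf{Step 3: compactness.} By \eqref{eq:localenergy}, the function
$t\mapsto\int\zeta\,d\mu_t^\eps$ has uniformly bounded variation, up to a uniform
$o(1)$. Helly's theorem gives a subsequence with
$\mu^\eps_t\rightharpoonup\mu_t$ for all $t$.

By \eqref{eq:local} and \eqref{eq:v}, we have
$\int_{t_1}^{t_2}\!\int|\partial_tw|\le C(t_2-t_1)^{1/2}+o(1)$ for $t_1,t_2\in I$.
Moreover $\|Dw\|\le C$, and $\int(u-w)^2dx\le C\eps L$ at all times. On
$[0,\eps^2L]$, $u$ moves by $o(1)$ in $L^2$. Hence, along a subsequence,
$u\to\bar u$ in $C([0,T];L^1)$, where $\bar u$ is an integer-valued $BV$
function. By \eqref{eq:v}, $|D_{t,x}\bar u|\ll\mu_t\,dt$.

\medskip\noindent\textbf{Step 4: rectifiability.} Let $t$ be as in (e). Suppose
that $V$ is a measure on $\T\times\Sp$ such that the projection of $\ph(\nu)V$ on
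$\T$ is $\mu_t$, and the projection of $P(\nu)V$ has a measure as its divergence.
The polar of the latter projection at $x$ is a positive multiple of
$\int P(\nu)\,dV_x(\nu)$, where $V_x$ is the disintegration of $V$. If this matrix
annihilates $n\in\Sigma$, then $V_x$ is carried by $\pm n/|n|$, by \eqref{eq:ex}.
So its rank is at least $N-1$. By (R),
\begin{equation}\label{eq:rect}
\mu_t=\ph(\nu_{\Gamma_t})\,\theta\,\Hs^{N-1}\llcorner\Gamma_t,\qquad
\nu=\pm\nu_{\Gamma_t}(x)\quad V\text{-a.e.},
\end{equation}
with $\Gamma_t$ rectifiable and $\theta>0$.

By Fatou's lemma, for a.e.\ $t$ there is a subsequence along which
$\int(p+|F|/L)\,dx$ is bounded and the errors at time $t$ in \eqref{eq:local}, in
(b), and in (d) with $s=s_*$, tend to $0$. Here $\Omega\to\infty$ is fixed and
grows slowly in terms of $\eta$. Any limit $V$ of $|Dw|\,dx\otimes\delta_\nu$
along this subsequence has the properties above. So \eqref{eq:rect} holds, and
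$|D\bar u(t)|\le\theta\,\Hs^{N-1}\llcorner\Gamma_t$.

\medskip\noindent\textbf{Step 5: integrality.} We keep this time and this
subsequence. Take a point of $\Gamma_t$ at which $\mu_t$ has a tangent plane, say
$\{x_N=0\}$, at which $\bar u$ has one-sided limits $\bar u^\pm$, and at which
the limit of the measures $|F|\,dx/L$ has finite upper $(N-1)$-density. Almost
every point is of this kind.

Blow up at this point, at a scale which tends to $0$ slowly enough with $\eps$.
In the new variables $x=(x',x_N)$, all errors of Step~4 still tend to $0$ locally.
Moreover $|Dw|\,dx\rightharpoonup\theta\Hs^{N-1}\llcorner\{x_N=0\}$, and both
$D_{x'}w$ and the rescaled force tend to $0$ in $L^1_{\rm loc}$. Let $s$ be the
length $s_*$ in the new variables, and let $\chi(x_N)$ be a cutoff equal to $1$
on $[-1,1]$. Set
$$
f(x')=\int\chi\,|\partial_Nw|\,dx_N,\qquad
\tilde f(x')=\int\chi\;\varrho_{s/L}*|\partial_Nw|\,dx_N .
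$$
For $i<N$, the $i$-th row of $P(Dw)$ is $\ph(e_N)|\partial_Nw|e_i+o(1)$ in
$L^1_{\rm loc}$. By \eqref{eq:div} and \eqref{eq:local}, (C) applies to
$\tilde f$. Thus $\tilde f\to\theta$ in $L^1_{\rm loc}$.

To remove the mollifier, let $\psi=c_Ns\,\partial_N\varrho_s*w$, with $c_N$
chosen so that $\psi(0)=1$ for $w=\un_{\{x_N>0\}}$. Then $|\psi|+s|D\psi|\le C$.
By (d), $|\psi-\nu_N||Dw|\to0$ in $L^1_{\rm loc}$. Hence $f-f_1\to0$ in
$L^1_{\rm loc}$, where $f_1=\int\chi\psi\,\partial_Nw\,dx_N$. Now
$$
D_{x'}f_1=\int\big(D_{x'}(\chi\psi)\,\partial_Nw-\partial_N(\chi\psi)\,D_{x'}w\big)dx_N
$$
is $O(1/s)$ in $L^1_{\rm loc}$. Translations of length $s/L$ therefore change $f$
by $o(1)$, and $f\to\theta$ in $L^1_{\rm loc}$.

By (b), up to $o(1)$ the measure $|Dw|\,dx$ is carried by points near which $u$ is
$C^1$-close to a layer with almost vertical normal. In the original variables,
each such point lies on a vertical segment of length $C\Omega\eps$ centred at a
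point of $\{u\in\frac12+\Z\}$. The closeness to a layer holds on a much longer
segment. So these segments are pairwise disjoint, and on each of them $w$ is
monotone with variation $1+o(1)$. Let $f_+(x')$ and $f_-(x')$ count the increasing
and the decreasing segments in $\{|x_N|<1\}$. Then
$$
f-(f_++f_-)\to0,\qquad\int\chi\,\partial_Nw\,dx_N-(f_+-f_-)\to0\qquad\text{in }L^1_{\rm loc}.
$$
The last integral tends to $\bar u^+-\bar u^-$. Hence $\theta$ is an integer, and
$\theta-|\bar u^+-\bar u^-|$ is even and non-negative.

\medskip\noindent\textbf{Step 6: Brakke's inequality.} We return to the sequence
of Step~3. By \eqref{eq:v}, the measures $a\,dx\,dt\otimes\delta_{(\nu,v^\eps)}$
have bounded second moments. Along a subsequence they converge, and the
integrals of continuous functions of linear growth converge too. Write the
$(t,x,\nu)$-marginal of the limit as $V_t\,dt$. By \eqref{eq:div},
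\eqref{eq:local} and \eqref{eq:v}, Step~4 applies to $V_t$ for a.e.\ $t$. So in the
limit $\nu$ is, up to sign, the normal to $\Gamma_t$.

Let $v(t,x)$ be the conditional mean of the velocity variable given $(t,x)$. It is
parallel to $\nu$. The last relation in \eqref{eq:v} gives
Definition~\ref{def:brakke}(ii) with $H=v/m(\nu)$. Finally, insert \eqref{eq:v} in
\eqref{eq:localenergy}. The flux converges because $(v\cdot\nu)D\ph(\nu)$ is even
in $\nu$ and linear in $v$. The dissipation is handled by lower semicontinuity and
Jensen's inequality. This proves Definition~\ref{def:brakke}(iii).

\medskip\noindent\textbf{Step 7: transport.} Let $\mu=\mu_t\,dt$ and
$\tilde v=(v\cdot\nu)D\ph(\nu)/\ph(\nu)$. By \eqref{eq:localenergy}, the
space-time divergence of $(1,\tilde v)\mu$ is a finite measure. Let $\Xi$ be the
space-time jump set of $\bar u$. Since $\Hs^N\llcorner\Xi\ll\mu$, at
$\Hs^N$-a.e.\ point of $\Xi$ the blow-up of $(1,\tilde v)\mu$ is a positive
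multiple of $(1,\tilde v)\Hs^N$ restricted to the tangent plane of $\Xi$. At a.e.\
such point the divergence has finite upper $N$-density, so the blow-up is
divergence free. Hence $(1,\tilde v)$ is tangent to $\Xi$, that is,
$\partial_t\bar u+\tilde v\cdot D\bar u=0$. As $D\bar u$ is parallel to $\nu$ and
$\tilde v\cdot\nu=v\cdot\nu$, the theorem is proved. \qed

\section{Construction of the barriers}\label{sec:barrier}

The aim of this section is Proposition~\ref{prop:volume}. It bounds the volume of
a neighbourhood of the front by the energy near the points where $u$ is a single
flat layer.

\paragraph{The barrier.} Let $R_0=\eps e^{\sqrt L}$, let $R_1>0$ be a small
constant, and write $\ell=\ell(R)=\ln(R/\eps)$. Let $\psi$ be a smooth
non-decreasing function of $\ph^\circ(x)$ which is constant near $0$ and equals
$\ph^\circ$ where $\ph^\circ\ge\frac12$. For $R\in[R_0,R_1]$, set
$\psi_j(x)=R\psi(x/R)-jR$ and
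$$
\Phi_R=\sum_{j=1}^{2M}q\Big(\frac{\psi_j}\eps\Big)+C_0\frac{\eps\ell}R,\qquad
\mathfrak q=\sum_{j=1}^{2M}\dot q\Big(\frac{\psi_j}\eps\Big).
$$
Note that $\Phi_R>2M$ where $\ph^\circ\ge(2M+1)R$.

\begin{lem}\label{lem:barrier}
If $C_0$ is large, there is $c_0>0$ such that
\begin{gather}
c\,\mathfrak q+\eps^2/R^2\le-\eps\,\partial_R\Phi_R\le C(\mathfrak q+\eps^2\ell/R^2),\label{eq:dR}\\
A\Phi_R+\frac{W'(\Phi_R)}\eps\ge
\begin{cases}-C\ell/R&\text{everywhere},\\ \ell/R&\text{where }\mathfrak q\le c_0.\end{cases}\label{eq:super}
\end{gather}
\end{lem}
\begin{proof}
We have $\frac12\le-\partial_R\psi_j\le C$, which gives \eqref{eq:dR}. Let
$q_j=q(\psi_j/\eps)$. By the equation for $q$,
\begin{multline*}
Aq_j(x)+\ph(D\psi_j(x))\frac{W'(q_j(x))}\eps\\
=\int\Big[q\Big(\frac{\psi_j(x)+D\psi_j(x)\cdot z}\eps\Big)-q\Big(\frac{\psi_j(x+z)}\eps\Big)\Big]J\,dz .
\end{multline*}
The two numerators differ by at most $C|z|^2/R$. The regions $|z|\le\eps$ and
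$|z|\ge cR$ contribute $O(1/R)$.

If $|\psi_j(x)|\le R/4$, then $\ph(D\psi_j(x))=1$. On an annulus $|z|\sim s$ we
use the monotonicity of $q$ and integrate first in the direction $D\psi_j(x)$. The
integral of the absolute value of the bracket is at most $Cs^{N+1}/R$. So each of
the $O(\ell)$ dyadic annuli contributes $O(1/R)$. If $|\psi_j(x)|>R/4$, both the
integral and $W'(q_j)/\eps$ are $O(1/R)$, by \eqref{eq:decay}. In all cases
$|Aq_j+W'(q_j)/\eps|\le C\ell/R$.

At a given point, all the $q_i$ but one, say $q_j$, are within $C\eps/R$ of an
integer. The left-hand side of \eqref{eq:super} is therefore
$W''(q_j+o(1))\,C_0\ell/R+O(\ell/R)$, where the last constant does not depend on
$C_0$. Where $\mathfrak q$ is small, $q_j$ is close to an integer and $W''\ge c$.
\end{proof}

\paragraph{Sliding the barrier.} Let $\Phi_R^-$ be defined like $\Phi_R$, from the
standing wave $1-q(-r)$ of the potential $W(-\,\cdot)$. For $(t,y)\in I\times\T$,
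let $d(t,y)$ be the largest $R\in[R_0,R_1]$ such that, for some $k\in\Z$,
\begin{equation}\label{eq:adm}
-\Phi_R^-(x-y)\le u(t,x)-k\le\Phi_R(x-y)\qquad\text{for all }x\in\R^N .
\end{equation}
We put $d=R_0$ if there is no such $R$. The function $d$ plays the role of the
distance to the front. By \eqref{eq:reg} and \eqref{eq:dR}, it is Lipschitz in $t$
for fixed $\eps$.

If $d=d(t,y)>R_0$, then
\begin{equation}\label{eq:clear}
|u-k|\le C\eps\ell(d)/d\quad\text{on }B_{cd}(y).
\end{equation}
Conversely, if $R\in[R_0,R_1]$ and $\dist(u,\Z)\le\eps\ell(R)/R$ on $B_{CR}(y)$,
then $d(t,y)\ge R$. It follows that
\begin{equation}\label{eq:thick}
\{u\in\tfrac12+\Z\}\subset\{d=R_0\},\qquad\Nb_\rho(\{d\le\rho\})\subset\{d\le C\rho\}\quad(\rho\ge R_0).
\end{equation}
If $d(t,y)=R_0$, it also follows that $\dist(u,\Z)\ge e^{-\sqrt L}$ somewhere in
$B_{CR_0}(y)$. By \eqref{eq:reg}, the integral of $W(u)$ over the doubled ball is
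then at least $c\eps^Ne^{-(N+2)\sqrt L}$. Since $\int W(u)\le C\eps L$, we obtain
\begin{equation}\label{eq:bottom}
|\{d=R_0\}|\le\eps e^{C\sqrt L}.
\end{equation}

\paragraph{Contact points.} If $R_0<d(t,y)<R_1$, equality holds in \eqref{eq:adm},
with $R=d(t,y)$, at some point $x\in B_{CR}(y)$. We call it a \emph{contact point}.
We discuss contacts with the upper barrier; the others are symmetric. For
$1\le\lambda\le L$, we say that $(t,y)$ is \emph{$\lambda$-slow} if $\partial_td$
exists there and $\partial_td\le\lambda\ell(d)/(Ld)$.

\begin{lem}\label{lem:contact}
Let $R=d(t,y)\in(R_0,R_1)$, and suppose that $\partial_td(t,y)$ exists. Then
$\partial_td\ge-C\ell/(LR)$. If $(t,y)$ is $\lambda$-slow and $x$ is a contact
point, then
\begin{equation}\label{eq:defect}
\mathcal I:=\int\big(k+\Phi_R(x+z-y)-u(x+z)\big)J\,dz\le\frac{C\lambda\ell}R,\qquad
\mathfrak q(x-y)\ge\frac c\lambda .
\end{equation}
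\end{lem}
\begin{proof}
The function $t'\mapsto k+\Phi_{d(t',y)}(x-y)-u(t',x)$ has a local minimum at $t$.
Hence $\partial_tu=\partial_R\Phi_R\,\partial_td$, and \eqref{eq:pn} at $(t,x)$ reads
$$
\eps L\,|\partial_R\Phi_R|\,\partial_td=A\Phi_R+\eps^{-1}W'(\Phi_R)+\mathcal I .
$$
Since $\mathcal I\ge0$, all claims follow from Lemma~\ref{lem:barrier}.
\end{proof}

In the slow case, \eqref{eq:decay} gives $|\psi_j(x-y)|\le C\sqrt\lambda\,\eps$ for
one $j$. Let $\xi=D\ph^\circ(x-y)\in\Sigma$, let
$l(z)=\psi_j(x-y)+\xi\cdot(z-x)$, and consider the layer $U=k+j-1+q(l/\eps)$. On
$B_s(x)$ with $s\le cR$,
\begin{equation}\label{eq:taylor}
k+\Phi_R(\cdot-y)=k+j-1+q\Big(\frac{l+O(s^2/R)}\eps\Big)+O\Big(\frac{\eps\ell}R\Big).
\end{equation}
So the barrier differs from $U$ by at most $C(s+\eps\ell)s^N/R$ in $L^1(B_s(x))$.

\begin{defi}[Flat points]
The set $\Fl(r)$ consists of those $(t,x)\in I\times\T$ for which there is a layer
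$U$, with midplane within $\eps L$ of $x$, such that
$$
\int_{B_s(x)}|u-U|\le\frac{s^{N+1}}r\qquad\text{for all }s\ge\eps .
$$
\end{defi}
By \eqref{eq:defect} and \eqref{eq:taylor}, the contact points of a slow point with
$d\ge r$ lie in $\Fl(r/L^3)$. Put
$$
\beta=\frac1{4(N+1)},\qquad s(r)=\eps\,(r/\eps)^\beta .
$$
Let $r\ge R_0$ and $(t,x)\in\Fl(r/L^3)$. On a ball about $x$ whose radius is a
fixed multiple of $s(r)$, the integral of $|u-U|$ is at most
$CL^3\eps^N(r/\eps)^{-3/4}=o(\eps^N)$. By \eqref{eq:reg} and interpolation,
\begin{equation}\label{eq:uniform}
|u-U|+\eps|Du-DU|=o(1)\quad\text{on }B_{Cs(r)}(x),\text{ for any fixed }C .
\end{equation}

\paragraph{The volume estimate.} Let $\mathfrak m(r)=\min\{L/\ell(r),\,1+\|p\|\}$.

\begin{prop}\label{prop:volume}
Let $R_0\le r\le R_1/4$, $1\le\lambda\le L$ and $E\subset I\times\T$. Set
$Z=\Nb_{Cr}(E)\cap\Nb_{s(r)}(\Fl(r/L^3))$. Then
\begin{equation}\label{eq:volume}
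\frac{|E\cap\{r<d\le2r\}|}r\le C\lambda^{N-1}\min\Big\{\int_Zp,\ \frac1{\ell(r)}\int_Ze\Big\}
+\frac{C\,\mathfrak m(r)}\lambda .
\end{equation}
Moreover,
\begin{equation}\label{eq:content}
|\{d\le r\}|\le Cr\,\mathfrak m(r)+\eps e^{C\sqrt L}.
\end{equation}
\end{prop}

\begin{proof}
Write $\ell=\ell(r)$.

\medskip\noindent\textbf{Step 1: points which are not slow.} Fix $y$ and truncate
$d(\cdot,y)$ to $[r,2r]$. The positive variation of the truncation exceeds its
negative variation by at most $r$. By Lemma~\ref{lem:contact}, the set of points
of $\{r<d\le2r\}$ which are not $\lambda$-slow therefore has measure at most
\begin{equation}\label{eq:fast}
C\lambda^{-1}\big(|\{r<d\le2r\}|+r^2L/\ell\big).
\end{equation}
Note that $rL/\ell\le C$.

\medskip\noindent\textbf{Step 2: nearby contacts have nearby normals.} Fix $t$. Let
$y$ be slow with $r<d\le2r$ and an upper contact point $x$, and let $\xi,l,U$ be as
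above. Let $C_1$ be a large constant. There are at least $c\ell$ dyadic radii $s$
between $\eps(r/\eps)^{\beta/2}$ and $s(r)$. The integrand of $\mathcal I$ is
non-negative. So by \eqref{eq:defect} and \eqref{eq:taylor}, one of these radii
satisfies
\begin{equation}\label{eq:ring}
\int_{B_{C_1s}(x)}|u-U|\le C\lambda s^{N+1}/r .
\end{equation}
Let $y'$ be another such point, with $x',\xi',l',U'$, and suppose that
$x'\in B_s(x)$. We claim that
\begin{equation}\label{eq:normals}
|\xi-\xi'|\le C\lambda s/r .
\end{equation}

By \eqref{eq:uniform}, $U-U'=o(1)$ on $B_{C_1s}(x)$. So $U$ and $U'$ connect the
same integers, and $l-l'=o(\eps)$ on the slab
$\mathcal S=B_{C_1s}(x)\cap\{|l|\le\eps\}$. In particular $\xi-\xi'=o(1)$.

At $x'$, the second barrier equals $u$, so it lies below the first one. Since
$\dot q\ge c/\lambda$ near $l'(x')/\eps$, \eqref{eq:taylor} gives
$$
(l-l')(x')\ge-Cs^2/r-C\lambda\eps^2\ell/r\ge-Cs^2/r .
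$$
Next, $u$ lies below the second barrier everywhere. With \eqref{eq:ring} and
\eqref{eq:taylor}, this gives $\int_{\mathcal S}(U-U')_+\le C\lambda s^{N+1}/r$. On
$\mathcal S$ we have $(U-U')_+\ge c(l-l')_+/\eps$, and
$|\mathcal S|\ge c\eps s^{N-1}$. So the mean of $(l-l')_+$ on $\mathcal S$ is at
most $C\lambda s^2/r$.

As $\xi$ and $\xi'$ are close points of $\Sigma$, the component of $\xi-\xi'$
orthogonal to $\xi$ is at least $c|\xi-\xi'|$. For $C_1$ large we thus have
$(l-l')(z)\ge(l-l')(x')+s|\xi-\xi'|$ on a fixed fraction of $\mathcal S$. This
proves \eqref{eq:normals}.

\medskip\noindent\textbf{Step 3: covering.} We have
$y'=x'-\ph^\circ(x'-y')D\ph(\xi')$. By \eqref{eq:normals}, $y'$ lies within
$C\lambda s$ of a segment of length $Cr$ determined by $x$ and $\xi$. So the set
of such $y'$ has measure at most $C\lambda^{N-1}rs^{N-1}$. On the other hand,
\eqref{eq:uniform} gives
$$
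\int_{B_s(x)}p\ge cs^{N-1},\qquad\int_{B_s(x)}e\ge cs^{N-1}\ln(s/\eps)\ge c\,\ell s^{N-1}.
$$
If $y\in E_t$, then $B_s(x)\subset Z_t$. By Besicovitch's theorem, a subfamily of
these balls with bounded overlap covers the contact points. We do the same for
lower contacts and integrate in $t$. This bounds the contribution of the slow
points by the first term of \eqref{eq:volume}.

Take $E=I\times\T$ and $\lambda$ a large constant. The first term of
\eqref{eq:fast} can be absorbed, and we get
$|\{r<d\le2r\}|\le Cr\,\mathfrak m(r)$. Inserting this in \eqref{eq:fast} gives
\eqref{eq:volume}. Summing it over dyadic radii and adding \eqref{eq:bottom} gives
\eqref{eq:content}.
\end{proof}

\section{Proof of Proposition~\ref{prop:structure}}\label{sec:structure}

The barriers say nothing about energy which might concentrate on a small set that
they never touch. The following lemma excludes this. It says that the pressure in
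an almost divergence free stress is almost constant at most scales.

\begin{lem}[A pressure spreads]\label{lem:spread}
Let $K$ be a large integer. Let $\sigma\ge0$, the vector field $f$ and the matrix
fields $Y,R$ be integrable on $I\times\T$. Assume that
$$
Y-\sigma\Id\in\Co\ \text{ a.e.},\qquad\dv Y=f+\dv R,\qquad\|\sigma\|=1,\qquad\|Y\|\le K .
$$
Then, for $\Lambda\ge1$ and $0<s_0\le K^{-2}/2$,
$$
\frac1\Lambda\int_{s_0e^{-\Lambda}}^{s_0}\|sDG_s*\sigma\|\frac{ds}s
\le C\ln K\bigg\{\Big(\frac{\ln^2K}\Lambda\Big)^{1/4}+\|R\|+s_0K^2\|f\|+\frac1K\bigg\}.
$$
\end{lem}
We prove it in Section~\ref{sec:spread}, and now turn to the proposition.

\medskip\noindent\textbf{Step 1: the potential energy is close to flat points.} Let
$$
E=\big\{(t,x):\ d(t,x)\le r_*,\ \ \dist(x,\Fl(r)_t)>rL^{-2N-7}\ \text{ for all }r\in[r_*,1]\big\}.
$$
By \eqref{eq:clear}, the integral of $p$ on $\{d>r_*\}$ tends to $0$. We claim that
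\begin{equation}\label{eq:bad}
\int_Ep\to0 .
\end{equation}
Suppose that $\int_Ep$ is bounded from below along a sequence. In this step,
constants may depend on the lower bound. Let $\sigma=\un_Ep/\int_Ep$ and
$\sigma_s=G_s*\sigma$.

\smallskip\emph{Choice of a block of scales.} By \eqref{eq:thick} and
\eqref{eq:content}, half of the mass of $\sigma_{r_*}$ lies in a set of measure at
most $Cr_*$. Hence $\iint\sigma_{r_*}\ln\sigma_{r_*}\ge\frac12\sqrt L-C$. On the
other hand $\sigma_1\le CL$, by \eqref{eq:energy}. The Cauchy--Schwarz inequality
gives
$$
-s\frac d{ds}\iint\sigma_s\ln\sigma_s=s^2\iint\frac{|D\sigma_s|^2}{\sigma_s}
\le\|sD\sigma_s\|^{1/2}\Big(s^3\iint\frac{|D\sigma_s|^3}{\sigma_s^2}\Big)^{1/2},
$$
and the last factor is bounded, by Jensen's inequality. So the bounded function
$\|sD\sigma_s\|$ has mean at least $c$ on $[r_*,1]$ for the measure $ds/s$.

Let $\Lambda=(\ln L)^8$, and cut $[r_*,1]$ into about $\sqrt L/\Lambda$ blocks
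$[s_1,s_0]$ with $s_1=s_0e^{-\Lambda}$. A fixed fraction of them satisfy
\begin{equation}\label{eq:rough}
\frac1\Lambda\int_{s_1}^{s_0}\|sD\sigma_s\|\frac{ds}s\ge c .
\end{equation}
The shells $Z'=\{s_1L^{-2N-13}\le\dist(x,E_t)\le s_0L^{11}\}$ of the various blocks
have bounded overlap. So there is a block, not among the first two or the last two,
which satisfies \eqref{eq:rough} and $L^{-1}\int_{Z'}e\le C\Lambda/\sqrt L$.

\smallskip\emph{An almost positive stress.} Let $\delta=s_1/L$. Let $\zeta$ be a
fixed even bump function rescaled to size $\delta$, with $\int\zeta^2=1$. Apply
Lemma~\ref{lem:loc} at scale $\delta$ around each point $x$ to $u-k$, where $k$ is
the integer nearest to $u(x)$. This gives
$$
\zeta^2*S=\tilde S-\tilde R,\qquad\tilde S-(\zeta^2*p)\Id\in\Co,\qquad|\tilde R|\le\frac C{\delta+d}.
$$
Indeed, $|\tilde R|\le C/\delta$ always. If $d\ge C\delta$, then \eqref{eq:clear}
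gives $|\tilde R|\le C\delta^{-1}((\eps L/d)^2+\delta/d)\le C/d$.

Let $E'=\Nb_{s_0L^{10}}(E)$. By \eqref{eq:thick}, $d\le Cs_0L^{10}$ on $E'$. Apply
\eqref{eq:volume} to $E'$, with $\lambda=(\ln L)^{10}$, for the $O(\Lambda)$ dyadic
radii $r$ between $\delta/L$ and $Cs_0L^{10}$. By the definition of $E$, the set $Z$
lies in $Z'$. For $d\le\delta/L$ we use \eqref{eq:content}. We obtain
$$
\int_{E'}|\tilde R|\le\frac CL+C\Lambda\Big(\frac{\lambda^{N-1}\Lambda}{\sqrt L}+\frac1\lambda\Big)\le\frac C{(\ln L)^2}.
$$

Let $\chi$ be a cutoff equal to $1$ on $\Nb_{s_0}(E)$ and to $0$ outside $E'$, with
$|D\chi|\le C/(s_0L^{10})$. Then
$$
\dv(\chi\tilde S)=\chi\,\zeta^2*F+(\zeta^2*S)D\chi+\dv(\chi\tilde R).
$$
We apply Lemma~\ref{lem:spread} to $Y=\chi\tilde S/\int_Ep$ and $\zeta^2*\sigma$,
with $K=\lfloor L^2\rfloor$. By \eqref{eq:div},
$s_0K^2\|f\|\le C(e^{-\Lambda}L^6+L^{-5})$. So the right-hand side of the lemma tends
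to $0$. Replacing $\zeta^2*\sigma$ by $\sigma$ changes the left-hand side by
$O(1/L)$. This contradicts \eqref{eq:rough} and proves \eqref{eq:bad}.

\medskip\noindent\textbf{Step 2: thin cylinders.} For $0\le j\le\sqrt L$ with
$r_j:=L^{-3j}\ge r_*/L^3$, set
$$
\rho_j=r_jL^{-2N-1},\qquad b_j=\rho_j/L^2 .
$$
Fix $t$. We say that $x$ is \emph{of generation $j$} if
$\dist(x,\Fl(r_j)_t)\le b_j/L$. By Step~1, the points which belong to no
generation carry a vanishing part of $\|p\|$. A point $x$ of generation $j$ is
within $o(b_j)$ of the midplane of a layer $U$ such that
\begin{equation}\label{eq:flat}
\int_{B_{C\rho_j}(x)}|u-U|\le C\rho_j^{N+1}/r_j=o(b_j^N).
\end{equation}
Let $n\in\Sigma$ be the direction of $U$, and let $x_0$ be the point of the midplane
nearest to $x$. Use the coordinates $x_0+x'+\tau n^*$, with $x'\in n^\perp$. The
volume element is $|n|^{-1}dx'd\tau$. Dropping the index $j$, we attach to $x$ the
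cylinders
$$
\mathcal Z=\{|x'|<\rho,\ |\tau|<b\},\qquad\mathcal Z^-=\{|x'|<\rho-b,\ |\tau|<b/2\}.
$$
Every point of generation $j$ in $B_{c\rho}(x)$ lies in $\mathcal Z$, as one sees by
comparing \eqref{eq:flat} for the two points.

For $j=0,1,\dots$ in turn, consider the points of generation $j$ which lie in no
cylinder already chosen. Take a maximal $c\rho_j$-separated subset of them, and choose
the attached cylinders. The chosen cylinders cover all generations. The inner
cylinders $\mathcal Z^-$ have bounded overlap. This is clear within one generation. A
later cylinder has diameter $o(b)$ and contains a point outside $\mathcal Z$, so it
misses $\mathcal Z^-$.

A \emph{line} is a segment $\{x'=\text{const}\}$ of a chosen cylinder. For a function
$f$ of the line, let $\langle f\rangle$ be its integral in $x'$, summed over the chosen
cylinders and integrated over $t\in I$. (All estimates below are obtained at fixed
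$t$, so one may use upper integrals and disregard the measurability of the choice.)

By \eqref{eq:flat}, in each cylinder all lines but a fraction $o(1)$ have
$|x'|<\rho-b$ and meet $\{u\in\frac12+\Z\}$ at a height $|\tau|<b/4$. By
\eqref{eq:thick}, $\mathcal Z^-$ therefore contains a part of $\{d\le C\sqrt\eps\}$
of volume at least $c\sqrt\eps\,\rho^{N-1}$. Now \eqref{eq:content} gives
\begin{equation}\label{eq:base}
\langle1\rangle\le C .
\end{equation}

\noindent\textbf{Step 3: a sharp upper bound.} Let $\mathcal P=\int_{-b}^bp\,d\tau$
and $p_0=\int_\R W(q)$. We claim that
\begin{equation}\label{eq:upper}
\langle\mathcal P-p_0\rangle\le o(1).
\end{equation}

Let $\zeta=\zeta_1(|x'|)\zeta_2(\tau)$ be a smooth compactly supported function, with
$\int\zeta_1^2\,dx'=1$ and $\zeta_2=1$ on $[-1,1]$. We first show that, for uniformly
bounded functions $f_i$, each of them Lipschitz,
\begin{equation}\label{eq:lsc}
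f_i\to\un_{\{\tau>0\}}\ \text{in }L^1_{\rm loc}\quad\Longrightarrow\quad
\liminf\int\zeta^2\ex_n(S^0[f_i])\ge-p_0/|n| .
\end{equation}
In Lemma~\ref{lem:loc}, the term $\mathcal R(f_i)$ converges. The Fourier term is
lower semicontinuous, because $\ex_n(P(\xi))\ge0$. For the particular sequence
$f_i=q(i\tau)$ the Fourier term converges. Indeed,
$\ex_n(P(\xi))\le C\dist(\xi,\R n)$, and the derivatives of $\zeta f_i$ along
$n^\perp$ converge in $L^2$. So it suffices to compute the limit for this sequence.

The function $q(i\tau)$ is a layer with $\eps=1/i$. Its stress is divergence free,
depends only on $\tau$, and vanishes at infinity. Hence
$\ex_n(S^0[f_i])=-iW(f_i)$, and the limit is $-p_0/|n|$. This proves \eqref{eq:lsc}.
The same argument applies when $n$ varies along the sequence.

Now consider a chosen cylinder. Let $\chi_0(x')$ be the convolution of a non-negative
cutoff with $b^{1-N}\zeta_1^2(|x'|/b)$. We arrange that $\chi_0=1$ for $|x'|\le\rho$,
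that $\chi_0=0$ for $|x'|\ge(1+L^{-1/4})\rho$, and that $\chi_0\le1$ and
$|D\chi_0|\le CL^{1/4}/\rho$. By \eqref{eq:flat}, \eqref{eq:lsc} applies uniformly to
$u$, minus an integer, rescaled by $b$ around any point of the midplane with
$|x'|\le2\rho$. Averaging over these points gives
$$
\int\chi_0\,\zeta_2^2(\tau/b)\,\ex_n(S^0[u])\ge-\frac{p_0+o(1)}{|n|}\int\chi_0\,dx' .
$$
Test $\dv S=F$ with
$X=\chi_0(x')\,\zeta_2(\tau/\rho)\big(\int_0^\tau\zeta_2^2(\tau'/b)\,d\tau'\big)n^*$,
which satisfies $|X|\le Cb$. We get
$$
\int\chi_0\,\zeta_2^2(\tau/b)\big(\ex_n(S^0[u])+p\big)
\le C\int_{B_{C\rho}(x_0)}\big(L^{-7/4}|S|+b|F|\big).
$$
The balls on the right overlap at most $C\sqrt L$ times, and $b\le L^{-7}$. By
\eqref{eq:div}, the sum of the right-hand sides, integrated in time, tends to $0$.
Together with \eqref{eq:base}, this proves \eqref{eq:upper}. In particular
$\|p\|\le C$. With Lemma~\ref{lem:grad}, this is (a).

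\medskip\noindent\textbf{Step 4: most lines cross a layer.} We now know that
$\mathfrak m\le C$ at all scales. Fix $\eta>0$ and let
$E^\eta=\{u\in\frac12+\Z\}\setminus\La^\eta$. Fix also $\lambda\ge1$ and an integer
$i_0$. For $1\le i\le i_0$, define $\delta_i$ by $\ell(\delta_i)=(\beta/2)^iL$.

Apply \eqref{eq:volume} to $\Nb_{\delta_i}(E^\eta)\subset\{d\le C\delta_i\}$, for the
dyadic radii $r\in[\delta_i/L,C\delta_i]$. By \eqref{eq:uniform}, the points of
$\Fl(r/L^3)$ are at distance at least $2s(r)$ from $E^\eta$. So $Z$ lies in the shell
$$
\{s(\delta_i/L)\le\dist(x,E^\eta_t)\le C\delta_i\}.
$$
These shells are disjoint, so one of them carries at most $C/i_0$ of $\|p\|$. For
this $i$, using \eqref{eq:content} for $d\le\delta_i/L$, we obtain
$$
|\Nb_{\delta_i}(E^\eta)|/\delta_i\le C(\lambda^{N-1}/i_0+1/\lambda)+o(1).
$$
Consider a line with $|x'|<\rho-b$ which meets $E^\eta$ at a height $|\tau|<b/4$. It
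contains a segment of length $c\delta_i$ of
$\Nb_{\delta_i}(E^\eta)\cap\mathcal Z^-$. So the $\langle\cdot\rangle$-measure of these
lines obeys the same bound. Letting $\eps\to0$, then $i_0\to\infty$, then
$\lambda\to\infty$, we see that this measure tends to $0$. By a diagonal argument, this
remains true for some $\eta=\eta_\eps\to0$.

Call a line \emph{regular} if $|x'|<\rho-b$ and it contains a point of $\La^\eta$ with
$|\tau|<b/4$. We have shown that the other lines have measure $o(1)$.

\medskip\noindent\textbf{Step 5: conclusion.} Let $\Omega\to\infty$ slowly in terms of
$\eta$, with $\Omega=o(L)$. On each regular line choose a point of $\La^\eta$ as above,
with direction $\xi$. The \emph{core} of the line is the segment of half-length
$\Omega\eps$ about this point. Let $\mathcal P_0$ be the integral of $p\,d\tau$ over the
core. By the definition of $\La^\eta$ and \eqref{eq:convex},
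$$
\mathcal P\ge\mathcal P_0\ge p_0\min\Big\{2,\frac1{|\xi\cdot n^*|}\Big\}-o(1)
\ge p_0+c\dist(\xi,\pm n)^2-o(1).
$$
Comparing with \eqref{eq:upper}, we get $\langle|\mathcal P-p_0|\rangle\to0$. After
discarding a further set of lines of measure $o(1)$, we have, uniformly on regular
lines,
\begin{equation}\label{eq:regular}
\mathcal P=p_0+o(1),\qquad\mathcal P-\mathcal P_0=o(1),\qquad\xi=\pm n+o(1).
\end{equation}
The lines which are not regular contribute $o(1)$ to $\langle\mathcal P\rangle$. So $p$
is carried by the cores up to $o(1)$, which proves (b).

By (b) and Lemma~\ref{lem:grad}, both $\eps|Du|^2$ and $\gamma(u)^2/\eps$ are negligible
outside $\Nb_{2\Omega\eps}(\La^\eta)$. A ball of radius $\Omega\eps$ centred on
$\La^\eta$ carries at least $c(\Omega\eps)^{N-1}$ of $p$. By (a), this neighbourhood has
measure at most $C\Omega\eps$. On it, $\eps\ph(Du)-\gamma(u)$ is small in terms of $\eta$,
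since it vanishes for layers. As $\Omega$ grows slowly, (c) follows.

For (d), it suffices to consider points $x$ in the cores of regular lines. There
$\nu(x)=\xi/|\xi|+o(1)$. By \eqref{eq:regular} and $|Dw|\le Cp$, on the rest of the line
$w$ equals $\lfloor u(x)\rfloor+o(1)$ on one side of the core and
$\lfloor u(x)\rfloor+1+o(1)$ on the other. Write $z=z'+(n\cdot z)n^*$. Since
$\Omega\eps\ll s\ll b$, (d) holds with $w(x+z-z')$ in place of $w(x+z)$. The remaining
error at $x$ is at most
$$
Cs^{-N}\int_{|z'|\le Cs}\int_{-b}^b|w(x'+z',\tau)-w(x',\tau)|\,d\tau\,dz' .
$$
As $\mathcal P$ is bounded, the integral of this error against $p$ over the cores of one
cylinder is at most $C\int_{\mathcal Z}|D_{x'}w|$. We have $|D_{x'}w|\le o(1)\,p$ on the
cores and $|D_{x'}w|\le Cp$ elsewhere. So the total error tends to $0$, and (d) is
proved.

Finally, fix a small $\rho>0$. Suppose that $d(t,y)\ge C\rho$ along a sequence
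$\eps\to0$. By \eqref{eq:clear}, \eqref{eq:reg} and interpolation, on $B_{2\rho}(y)$ we
have $|u-k|\le C\eps L/\rho$ and $\eps|Du|\le C(\eps L/\rho)^{1/2}$. Hence
$e\le C/\rho$ on $B_\rho(y)$, and $\mu_t(B_\rho(y))=0$. Fatou's lemma and
\eqref{eq:content} now give $\int_0^T|\Nb_\rho(\spt\mu_t)|\,dt\le C\rho$. By Fatou's
lemma again, $\liminf_{\rho\to0}|\Nb_\rho(\spt\mu_t)|/\rho$ is finite for a.e.\ $t$.
This implies (e). \qed

\section{Proof of Lemma~\ref{lem:spread}}\label{sec:spread}

We show that in a typical cube $Y$ is close to a constant matrix times $\sigma$. This
matrix may be almost singular, so the closeness has to be measured after stretching the
degenerate direction.

\medskip\noindent\textbf{Step 1: an algebraic inequality.} For $n\in\Sigma$, let
$\Pi=n\otimes n^*$, which is a projection, and set
$$
a_1(Y)=(\Id-\Pi)Yn,\qquad a_2(Y)=(\Id-\Pi)^TY^Tn^* .
$$
Then
$$
Y=(\Id-\Pi)Y(\Id-\Pi)+a_1\otimes n^*+n\otimes a_2+\ex_n(Y)\,\Pi .
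$$
We claim that, for $Y\in\Co$,
\begin{gather}
(\Id-\Pi)Y(\Id-\Pi)=\frac{\tr Y}{N-1}(\Id-\Pi)+O(\ex_n(Y)),\label{eq:tang}\\
|a_1|+|a_2|\le C\ex_n(Y)+C\big[\tr Y\,(\ex_n(Y)-\ex(Y))\big]^{1/2}.\label{eq:off}
\end{gather}
Let $\mathsf B=D^2\ph(n)$. It annihilates $n$ and is positive definite on
$(n^*)^\perp$. For $Y=P(\xi)$ with $\xi=n+z\in\Sigma$, we have $a_1=-z+O(|z|^2)$ and
$a_2=-\mathsf Bz+O(|z|^2)$. By \eqref{eq:ex} and the evenness of $P$, both
\eqref{eq:tang} and
$$
|a_2-\mathsf Ba_1|\le C\ex_n(Y)
$$
hold for the generators of $\Co$. By linearity they hold on $\Co$.

For small $z\perp n^*$ and $n'=(n+z)/\ph(n+z)$, Taylor's formula gives
$$
\ex(Y)\le\ex_{n'}(Y)\le\ex_n(Y)+z\cdot(a_2+\mathsf Ba_1)+C|z|^2\tr Y .
$$
Choosing $z=-ca_1/\tr Y$, with $c$ small, gives \eqref{eq:off}.

\medskip\noindent\textbf{Step 2: a concave functional.} Let $\mathfrak L$ be the finite
family consisting of $\ex$, of $\tr$, and of the maps $Y\mapsto\tr Y+cY_{ij}$, with
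$c>0$ small. Each $l\in\mathfrak L$ is superadditive and satisfies $l(\Id)\ge1$ and
$0\le l\le C\tr$ on $\Co$. For a cube $Q=x+[0,\rho]^N$ at time $t$, write $\sigma(Q)$,
$Y(Q)$, $|R|(Q)$ and $|f|(Q)$ for the integrals over $Q$. Set
$$
\Psi(\rho)=\rho^{-N}\int_I\int_\T\sigma(Q)\sum_{l\in\mathfrak L}\ln\frac{l(Y(Q))}{\sigma(Q)}\,dx\,dt .
$$
We have $l(Y(Q))\ge\sigma(Q)$. With Jensen's inequality, this gives
$0\le\Psi\le C\ln K$.

Cut $Q$ into cubes $Q'$ of side $\rho K^{-7}$. If $\sigma(Q)>0$, let
$\alpha'=\sigma(Q')/\sigma(Q)$ and
$$
\Delta_Q=\sum_{l\in\mathfrak L}\sum_{Q'}\alpha'\ln\frac{\alpha'\,l(Y(Q))}{l(Y(Q'))}.
$$
Then
\begin{equation}\label{eq:tele}
\rho^{-N}\iint\sigma(Q)\Delta_Q\,dx\,dt=\Psi(\rho)-\Psi(\rho K^{-7}).
\end{equation}
For each $l$, the numbers $l(Y(Q'))/l(Y(Q))$ have sum at most $1$. So each inner sum in
$\Delta_Q$ is non-negative, and Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
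\sum_{Q'}\big|l(Y(Q'))-\alpha'\,l(Y(Q))\big|\le C\Delta_Q^{1/2}\,l(Y(Q))\qquad(l\in\mathfrak L).
\end{equation}

\noindent\textbf{Step 3: stretching.} Fix $Q$ with $\sigma(Q)>0$ and
$\Delta=\Delta_Q\le1$. Let $m_Q=\tr Y(Q)$ and $\vartheta=\ex(Y(Q))/m_Q$, so that
$\sigma(Q)/m_Q\le\vartheta\le2$. Let $n$ attain the minimum in $\ex(Y(Q))$. Set
$$
\Theta=\Id+(\vartheta^{-1/2}-1)\Pi,\qquad\mathcal E=Y-\frac{Y(Q)}{\sigma(Q)}\,\sigma .
$$
The map $Y\mapsto\Theta Y\Theta$ keeps the first block of the decomposition in Step~1. It
multiplies $a_1,a_2$ by $\vartheta^{-1/2}$ and $\ex_n$ by $\vartheta^{-1}$. We claim that
\begin{equation}\label{eq:stretch}
\big|(\Theta Y(Q)\Theta)^{-1}\big|\le\frac C{m_Q},\qquad
\sum_{Q'}|\Theta\,\mathcal E(Q')\,\Theta|\le C\Delta^{1/4}m_Q .
\end{equation}

By \eqref{eq:tang} and \eqref{eq:off},
$\Theta Y(Q)\Theta/m_Q=\frac1{N-1}(\Id-\Pi)+\Pi+O(\vartheta^{1/2})$. This gives the first
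bound for small $\vartheta$. For the other values of $\vartheta$, use that
$\ph(Y(Q)n')\ge\ex_{n'}(Y(Q))\ge\vartheta m_Q$ for all $n'\in\Sigma$.

For the second bound, apply \eqref{eq:pinsker} to the linear members of $\mathfrak L$. We
get $\sum|\mathcal E(Q')|\le C\Delta^{1/2}m_Q$, which handles the first block. Next apply
it to $l=\ex$. Since $\sum\ex_n(Y(Q'))=\ex(Y(Q))$, we get
$$
\sum_{Q'}(\ex_n-\ex)(Y(Q'))+\sum_{Q'}|\ex_n(\mathcal E(Q'))|\le C\Delta^{1/2}\vartheta m_Q .
$$
This handles the last block. By \eqref{eq:off} and the Cauchy--Schwarz inequality, it also
gives $\sum|a_i(\mathcal E(Q'))|\le C(\vartheta+\vartheta^{1/2}\Delta^{1/4})m_Q$ for
$i=1,2$. So the two remaining blocks contribute at most
$$
Cm_Q\min\{\vartheta^{1/2}+\Delta^{1/4},\ \Delta^{1/2}\vartheta^{-1/2}\}\le C\Delta^{1/4}m_Q .
$$
This proves \eqref{eq:stretch}.

\medskip\noindent\textbf{Step 4: the equation in a cube.} Let $s=\rho K^{-2}$. Let
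$\chi_Q\ge0$ be a fixed bump function, rescaled so as to be supported in the middle half of
$Q$. We claim that, for every $Q$,
\begin{multline}\label{eq:cube}
\int|sDG_s*(\chi_Q\sigma)|\,dx\\
\le C\ln K\Big\{\sigma(Q)\big(\Delta_Q^{1/4}+K^{-1}\big)+K^{-2}m_Q+|R|(Q)+\rho\,|f|(Q)\Big\}.
\end{multline}
The left-hand side is always at most $C\sigma(Q)$. So we may assume that $\sigma(Q)>0$,
$\Delta\le1$ and $\vartheta\ge K^{-2}$.

In the variable $y=\Theta^Tx$ we have $\Theta\dv_xY=\dv_y(\Theta Y\Theta)$. The equation
becomes
$$
D_y\sigma=\sigma(Q)\,(\Theta Y(Q)\Theta)^{-1}\Big[\Theta f+\dv_y\big(\Theta(R-\mathcal E)\Theta\big)\Big]
\quad\text{in }Q .
$$
Let $\sigma^r$ be the mollification of $\sigma$ with $\varrho_r$ in the variable $y$, for
$r_-=\rho K^{-3}\le r\le r_+=c\rho$. On $\spt\chi_Q$ it only involves values in $Q$. The
derivative $\partial_r\sigma^r$ is the convolution of $D_y\sigma$ with the kernel
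$-(y/r)\varrho_r(y)$. Using \eqref{eq:stretch} and $\sigma(Q)\le\vartheta m_Q$, we get
$$
r\int\chi_Q|\partial_r\sigma^r|\,dx
\le C\Big\{\rho\,|f|(Q)+|R|(Q)+\sigma(Q)\big(\Delta^{1/4}+K^{-1}\big)\Big\}.
$$
Here the term with $\mathcal E$ is estimated by freezing the kernel on each $Q'$. The frozen
sum is controlled by \eqref{eq:stretch}. The $y$-diameter of $Q'$ is at most
$C\rho K^{-6}\le CK^{-3}r$, and $\int_Q|\Theta\mathcal E\Theta|\le CK^2m_Q$. So the freezing
costs at most $CK^{-1}\sigma(Q)$.

Integrating in $r$, we see that $\int\chi_Q|\sigma^{r_-}-\sigma^{r_+}|$ is bounded by the
right-hand side of \eqref{eq:cube}. Two pieces of $\sigma$ remain. Since $\Theta^{-1}$ is
bounded, the piece $\sigma-\sigma^{r_-}$ contributes at most $C(r_-/s)\sigma(Q)$ to the
left-hand side of \eqref{eq:cube}. The piece $\sigma^{r_+}$ contributes at most
$s\int|D_x(\chi_Q\sigma^{r_+})|\le Cs\vartheta^{-1/2}\rho^{-1}\sigma(Q)$. Both are
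$O(K^{-1}\sigma(Q))$, and \eqref{eq:cube} follows.

\medskip\noindent\textbf{Step 5: summation.} The integral of $\rho^{-N}\chi_Q$ over all
positions of $Q$ is a positive constant. We integrate \eqref{eq:cube} over positions and
times, and use H\"older's inequality and \eqref{eq:tele}. For $\rho=sK^2$ we obtain
$$
\|sDG_s*\sigma\|\le C\ln K\Big\{\big(\Psi(\rho)-\Psi(\rho K^{-7})\big)^{1/4}+K^{-1}+\|R\|+\rho\|f\|\Big\}.
$$
Since $0\le\Psi\le C\ln K$, the integral of $\Psi(\rho)-\Psi(\rho K^{-7})$ against
$d\rho/\rho$ over any interval is at most $C\ln^2K$. Averaging in $s$ and using Jensen's
inequality proves the lemma. \qed

\end{document}
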